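\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\def\C{\mathcal C}
\def\Ps{\mathcal P}
\def\Qc{\mathcal Q}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\unit{\mathbf 1}
\def\ot{\otimes}
\def\del{\partial}
\def\Bord{\mathrm{Bord}}
\def\Surf{\mathrm{Surf}}
\def\Disk{\mathrm{Disk}}
\def\Diff{\mathrm{Diff}}
\def\Emb{\mathrm{Emb}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Map{\mathrm{Map}}
\def\Fun{\mathrm{Fun}}
\def\Mod{\mathrm{Mod}}
\def\LMod{\mathrm{LMod}}
\def\PrL{\mathrm{Pr}^{L}}
\def\Th{\mathrm{Th}}
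\def\HH{\mathrm{HH}}
\def\PV{\mathrm{PV}}
\def\pic{\mathrm{pic}}
\def\str{\mathrm{str}}
\def\id{\mathrm{id}}
\def\op{\mathrm{op}}
\def\mt{\mathsf{m}}

\begin{document}

\title[Discs, annuli and surfaces]{Discs, annuli and surfaces:\\
a classification of simple two-dimensional field theories by their genus zero part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed two-dimensional topological field theory with values in chain complexes has operations indexed by chains on the moduli spaces of surfaces of all genera. We call it simple if its states form an irreducible module for the operators obtained by placing states on an annulus. We prove that an indecomposable theory is simple exactly when its algebra of states is homologically smooth, and exactly when this algebra is Azumaya as an $E_2$-algebra. Conversely, every Azumaya framed $E_2$-algebra in $\Z/2$-graded complexes extends to all genera, uniquely up to an exponential of $\kappa$-classes. This carries reconstruction from genus zero beyond the semisimple case, and covers the Landau--Ginzburg model of every isolated hypersurface singularity. The extension theorem holds, with a single obstruction, in any presentably symmetric monoidal $\infty$-category.
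\end{abstract}

\maketitle

\section*{Introduction}

Every surface can be cut into pieces of genus zero, and one expects a field theory to be known once it is known on these pieces. For theories with values in vector spaces this is the classification by commutative Frobenius algebras. Berger and Kaufmann \cite[Theorem C]{BK} obtain it from an adjunction, by pushing the genus zero operations forward from trees to graphs.

The theories of string topology and mirror symmetry take values in chain complexes, and they see the full homotopy type of the moduli spaces. For open theories the adjunction survives the passage to chains, by the work of Costello \cite{Costello}. For closed theories it does not. The derived pushforward of the genus zero surfaces consists of handlebodies \cite{Giansiracusa}, and further generators have to be attached genus by genus \cite{Steinebrunner}. One therefore asks which closed theories are determined by genus zero, and which genus zero data extend. Teleman \cite{Teleman} answered this in cohomology when the algebra of states is semisimple. We identify the chain level form of his hypothesis, which allows nilpotent states, and we classify the indecomposable theories that satisfy it.

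A \emph{theory} is a symmetric monoidal functor $Z$ on the $\infty$-category $\Bord$ of closed oriented $1$-manifolds and cobordisms. Its \emph{state algebra} $V=Z(S^1)$ is a framed $E_2$-algebra. The factorization homology $U=\int_{S^1\times I}V$ of the annulus is an associative algebra which acts on $V$, through a map
\[
\rho:U\longrightarrow \End(V).
\]
As a complex, $U$ is the Hochschild chain complex of $V$. We call $V$ \emph{Azumaya} if it is dualizable, the functor $V\ot-$ is conservative, and $\rho$ is an equivalence.

Fix an algebraically closed field $k$ of characteristic zero and let $K=k[\beta^{\pm1}]$ with $\beta$ of degree two. Thus $K$-modules are $\Z/2$-graded complexes, and we write $H(-)$ for their homology. A theory in $K$-modules is \emph{indecomposable} if $H(V)$ is non-zero and has no idempotents other than $0$ and $1$. It is \emph{simple} if $H(V)$ is a simple $H(U)$-module. A non-separating annulus in a one-holed torus gives a \emph{handle map} $h:U\to V$, which sends $1$ to the Euler class of the Frobenius algebra $H(V)$.\vspace{1ex}

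{\bf Theorem A.}
{\em For a theory with values in $K$-modules the following are equivalent.
\begin{enumerate}
\item The theory is simple.
\item The theory is indecomposable and the image of $h$ in $H(V)$ contains a unit.
\item The theory is indecomposable and $V$ is homologically smooth as an associative algebra.
\item The state algebra $V$ is Azumaya.
\end{enumerate}}\vspace{1ex}

Table \ref{table} compares these conditions with the classical ones. The implication from (3) to (4) comes from the modular invariance of the torus, which turns the Mukai pairing of $V$ into the trace form of $\rho$.

\begin{table}[ht]
\begin{tabular}{l|l|l}
&in vector spaces&in $\Z/2$-graded complexes\\
\hline
irreducibility&no proper ideals&no proper $H(U)$-submodules\\
genus one&invertible Euler class&$h$ hits a unit\\
the diagonal bimodule&projective&perfect\\
state algebra&$k$&Azumaya\\
further parameters&one scalar&one scalar for each $\kappa_j$, $j\ge 0$\\
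model case&Morse critical point&isolated critical point\\
\end{tabular}
\vspace{1ex}
\caption{\label{table}Simple theories in the classical and in the derived setting.}
\end{table}

The extension problem for Azumaya algebras can be solved in any target. Write $\Th(V)$ for the space of theories together with an identification of their state algebra with $V$. Let $\mt$ be the connective cover of the Madsen--Tillmann spectrum $MTSO(2)$.\vspace{1ex}

{\bf Theorem B.}
{\em Let $V$ be an Azumaya framed $E_2$-algebra in a presentably symmetric monoidal $\infty$-category $\C$. There is a map of spectra $\alpha_V:\mt\to\pic(\C)$, the anomaly of $V$, such that $\Th(V)$ is equivalent to the space of nullhomotopies of $\alpha_V$. If $Z\in\Th(V)$, then $L\mapsto L\ot Z$ is an equivalence from the space of invertible theories to $\Th(V)$.}\vspace{1ex}

No trace, pairing or cyclic structure on $V$ is assumed. These are part of what a nullhomotopy provides. Over $K$ the anomaly always vanishes, and we arrive at the main result.\vspace{1ex}

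{\bf Theorem C.}
{\em Every Azumaya framed $E_2$-algebra $V$ over $K$ is the state algebra of a theory. The set $\pi_0\Th(V)$ is a torsor under the group $k^\times\times\prod_{j\ge1}k$ of invertible theories
\[
s_0^{\chi/2}\exp\Big(\sum_{j\ge1}s_j\beta^j\kappa_j\Big).
\]
Consequently $Z\mapsto Z(S^1)$ is a bijection from simple theories, up to equivalence and tensor product with invertible theories, to equivalence classes of Azumaya framed $E_2$-algebras.}\vspace{1ex}

Here $\chi$ is the Euler characteristic and the $\kappa_j$ are the Miller--Morita--Mumford classes. In particular, a simple theory is recovered from genus zero together with all its higher homotopies and its values on closed surfaces, up to an invertible factor.

Singularities supply simple theories which are not semisimple. For a potential $W$ and a volume form $\omega$, let $\PV(W,\omega)$ be the Batalin--Vilkovisky algebra of polyvector fields with differential $\{W,-\}$. Its homology is the Jacobian ring of $W$.\vspace{1ex}

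{\bf Theorem D.}
{\em Let $W\in k[[x_1,\dots,x_n]]$ have an isolated critical point at the origin.
\begin{enumerate}
\item The algebra $\PV(W,\omega)$ is Azumaya. It therefore extends to a simple theory, uniquely up to an invertible theory.
\item The same existence and uniqueness hold over the base of any formal unfolding of $W$.
\item In any theory with state algebra $\PV(W,\omega)$, the cohomology classes attached to connected surfaces with non-empty boundary are polynomials in the $\kappa$-classes.
\end{enumerate}}\vspace{1ex}

Our results concern smooth surfaces, and we do not treat the extension to nodal curves. Theorem C reduces the classification of simple theories to a problem in genus zero, but we do not list all Azumaya algebras. The closest earlier work is that of Teleman and the classification of modular functors by Brochier and Woike \cite{BW}. We compare with both in \S\ref{hist2} and \S\ref{hist3}.\vspace{1ex}

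The sections have the following content.

\noindent In \S1 we set up the correlators of a theory and characterize the Azumaya condition by means of them.

\noindent In \S2 we prove Theorem A by two computations in genus one.

\noindent In \S3 we describe theories through the slice categories of $\Bord$, construct the anomaly, and prove Theorems B and C.

\noindent In \S4 we treat Landau--Ginzburg models and prove Theorem D.

\section{Surfaces and their discs}

\subsection{Basic definitions}
We work with $\infty$-categories as in \cite{HTT,HA}, and all tensor products are derived. Manifolds are compact, smooth and oriented. We write $D$ for the disc and $A=S^1\times I$ for the annulus. Throughout, $\C$ is presentably symmetric monoidal with unit $\unit$.

The space of morphisms from $M$ to $N$ in $\Bord$ is $\coprod_C B\Diff_\del(C)$, where $C$ runs over the diffeomorphism classes of cobordisms. Every object of $\Bord$ is dualizable. The objects of the slice category $\Bord_{N/}$ are cobordisms $C:N\to P$. By isotopy extension, the space of morphisms from $C:N\to P$ to $C':N\to P'$ is the space of embeddings of $C$ into $C'\setminus P'$ which are the identity on $N$. The target functor $t:\Bord_{N/}\to\Bord$ sends an embedding to its complement. A cobordism $C:M\to N$ gives a gluing functor $C^*:\Bord_{N/}\to\Bord_{M/}$ with $t\circ C^*=t$.

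In particular $\Surf=\Bord_{\emptyset/}$ is the symmetric monoidal category of surfaces and embeddings into the interior. It acts on each $\Bord_{N/}$ by disjoint union. Let $\Disk\subset\Surf$ be the full subcategory of disjoint unions of discs.

\begin{df}
A \emph{framed $E_2$-algebra} is a symmetric monoidal functor $V:\Disk\to\C$. We also write $V$ for its value on $D$. A theory $Z:\Bord\to\C$ gives a symmetric monoidal functor
\[
F=Z\circ t:\Surf\to\C,\qquad F(S)=Z(\del S),
\]
and the \emph{state algebra} of $Z$ is the restriction of $F$ to $\Disk$.
\end{df}

\subsection{Factorization homology}\label{par:fh}
The left Kan extension of $V$ from $\Disk$ to $\Surf$ is denoted by $S\mapsto\int_SV$. We use the following facts from \cite{AF}. The functor $\int V$ is symmetric monoidal. If $N$ is a disjoint union of circles and intervals, then $N\times I$ is an associative algebra in $\Surf$ under stacking, and a surface with $N$ in its boundary is a module over it. Put $U(N)=\int_{N\times I}V$. The bar construction of two such modules $S$ and $S'$ is augmented by the glued surface, and the resulting \emph{excision map} is an equivalence:
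\begin{equation}\label{eq:excision}
\int_SV\ot_{U(N)}\int_{S'}V\ \xrightarrow{\ \sim\ }\ \int_{S\cup_NS'}V .
\end{equation}
In the same way the cyclic bar construction gives $\HH(U(N))\simeq\int_{N\times S^1}V$.

For an interval $N$, the algebra $U(N)$ is $V$ with its underlying associative structure. We denote it by $B$. A disc with two intervals in its boundary gives the diagonal $B$-bimodule. For the circle we obtain $U=U(S^1)$, whose underlying object is $\HH(B)$. The action of $A$ on $D$ defines $\rho:U\to\End(V)$.

\subsection{Correlators}
Let $Z$ be a theory with state algebra $V$. The universal property of the Kan extension gives a monoidal natural transformation
\[
c_S:\int_SV\longrightarrow F(S)=Z(\del S).
\]
We call $c_S$ the \emph{correlator} of $S$. It evaluates the theory on $S$ with states inserted in discs. As $c$ is natural and monoidal, it respects all the algebras, modules and bar constructions of \S\ref{par:fh}.

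\begin{lem}\label{lem:annulus}
The action of $F(A)$ on $F(D)=V$ is an equivalence of algebras $F(A)\simeq\End(V)$. Under this equivalence $c_A=\rho$.
\end{lem}
\begin{proof}
The action is induced by an embedding $A\sqcup D\to D$ whose complement consists of two cylinders. One is the identity of $S^1$ and the other is the pairing $S^1\sqcup S^1\to\emptyset$. Since $Z$ preserves dualities, the adjoint map $F(A)=V\ot V\to\End(V)$ is an equivalence. The second assertion is the naturality of $c$.
\end{proof}

\begin{lem}\label{lem:independent}
Let $S$ be a surface with boundary $P$. The module structures on $F(S)$ defined by submanifolds $N\subset P$, and the images under $F$ of the augmented bar constructions for gluing other surfaces to $S$, depend only on $P$ and not on $S$.
\end{lem}
\begin{proof}
These structures on $S$ are supported in a collar of $P$. They are thus the images of the same structures on $\id_P\in\Bord_{P/}$ under the $\Surf$-linear functor $S^*:\Bord_{P/}\to\Surf$. The $\Surf$-linear functor $F\circ S^*=Z\circ t$ does not involve $S$.
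\end{proof}

\begin{lem}\label{lem:Fexcision}
Suppose that $V\ot-$ is conservative and that $N$ is closed. Then for every gluing $S\cup_NS'$ the map
$F(S)\ot_{F(N\times I)}F(S')\to F(S\cup_NS')$
is an equivalence.
\end{lem}
\begin{proof}
Write $\del S=M\sqcup N$. Let $D_M$ be a union of discs with boundary $M$, and let $D'$ be a union of discs whose boundary is a second copy of $N$ with reversed orientation. Replacing $S$ by $S\sqcup D'$ tensors the map with $F(D')$, a tensor power of $V$. It is therefore enough to treat $S\sqcup D'$. This surface has the same boundary as $D_M\sqcup(N\times I)$, so by Lemma \ref{lem:independent} we may replace it by the latter. The map then becomes the tensor product of $F(D_M)$ with the equivalence $F(N\times I)\ot_{F(N\times I)}F(S')\simeq F(S')$.
\end{proof}

\subsection{Azumaya algebras}
\begin{df}
A framed $E_2$-algebra $V$ is \emph{Azumaya} if $V$ is dualizable, $V\ot-$ is conservative, and $\rho:U\to\End(V)$ is an equivalence.
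\end{df}

\begin{lem}\label{lem:morita}
Let $V$ be Azumaya and let $N$ be a union of $r$ circles. Let $X=V^{\ot r}$ be the left $U(N)$-module given by $r$ discs. Then $X\ot-:\C\to\LMod_{U(N)}(\C)$ is an equivalence, and $-\ot_{U(N)}X$ is conservative on right $U(N)$-modules.
\end{lem}
\begin{proof}
We have $U(N)\simeq X\ot X^\vee$ as left modules. The endofunctor $X\ot-$ of $\C$ is conservative, preserves colimits and has the left adjoint $X^\vee\ot-$. Hence it is monadic, with monad $X\ot X^\vee\ot-\simeq U(N)\ot-$, and the first claim follows from \cite[4.7.3.16]{HA}. The second follows from $Y\simeq(Y\ot_{U(N)}X)\ot X^\vee$.
\end{proof}

\begin{prop}\label{prop:allcorrelators}
If the state algebra of a theory is Azumaya, then all its correlators are equivalences.
\end{prop}
\begin{proof}
By Lemma \ref{lem:annulus}, $c$ is an equivalence on $N\times I$ for every closed $N$. Then \eqref{eq:excision} and Lemma \ref{lem:Fexcision} give
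\begin{equation}\label{eq:cglue}
c_{S\cup_NS'}\simeq c_S\ot_{U(N)}c_{S'} .
\end{equation}
Let $\hat S$ be obtained by capping all boundary circles of $S$ with discs. By \eqref{eq:cglue} and Lemma \ref{lem:morita}, $c_S$ is an equivalence if and only if $c_{\hat S}$ is. Since $c_D$ is an equivalence, so is $c_{S^2}$, and therefore so is $c_S$ for every connected $S$ of genus zero. Every closed connected surface is a union of two such surfaces along their boundaries. Thus \eqref{eq:cglue} settles the closed surfaces, and with them all surfaces.
\end{proof}

\section{Simple theories}

In this section $\C=\Mod_K$ and $Z$ is a theory. We regard the homology of a $K$-module as a super vector space over $k$. Then $H(V)$ is a finite-dimensional supercommutative Frobenius algebra with an even trace $\tau$. If $Z$ is indecomposable, then $H(V)$ is local with residue field $k$. Recall that $B$ is \emph{homologically smooth} if it is a perfect module over $B^e=B\ot B^{\op}$.

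\subsection{The handle map}
Let $\Sigma$ be a torus with one boundary circle and let $A\subset\Sigma$ be a non-separating annulus.

\begin{df}
The \emph{handle map} $h$ is the composite $U=\int_AV\to\int_\Sigma V\xrightarrow{c_\Sigma}V$.
\end{df}

The complement of $A$ in $\Sigma$ is a pair of pants. So if $u\in H(U)$ and $c_A(u)=\sum a_i\ot b_i$, then
\begin{equation}\label{eq:rhoh}
h(u)=\sum a_ib_i,\qquad \rho(u)(y)=\sum a_i\,\tau(b_iy).
\end{equation}

\begin{lem}\label{lem:12}
A simple theory is indecomposable, and $h(u)$ is a unit for some $u\in H(U)$.
\end{lem}
\begin{proof}
For an idempotent $e\in H(V)$ there is a map of $E_2$-algebras $V\to V[e^{-1}]$, see \cite[\S7.5]{HA}. The algebra $U$ and its action are functorial in the underlying $E_2$-algebra, because the annulus and the disc lie in the plane. The kernel $(1-e)H(V)$ is therefore an $H(U)$-submodule, and $e$ is $0$ or $1$.

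Let $\epsilon:H(V)\to k$ be the augmentation, and let $x\neq0$ be the element with $\tau(bx)=\epsilon(b)$ for all $b$. By simplicity $\rho(u)(x)=1$ for some $u$. Then \eqref{eq:rhoh} gives $\sum a_i\epsilon(b_i)=1$, so $\epsilon(h(u))=1$.
\end{proof}

\subsection{From the handle map to smoothness}

\begin{prop}\label{prop:23}
If $h(u)$ is a unit for some $u\in H(U)$, then $B$ is homologically smooth.
\end{prop}
\begin{proof}
We may assume that $u$ is even. Write $B_{ij}$ for a copy of the diagonal bimodule whose left and right actions are labelled $i$ and $j$. Choose two disjoint radial strips in $A$. Label the ends of the first by $1,2$ and those of the second by $3,4$, so that $1$ and $4$ lie on one boundary circle and $3$ and $2$ on the other. We obtain a map
\begin{equation}\label{eq:saddle}
B_{12}\ot B_{34}\longrightarrow\int_AV\xrightarrow{\ c_A\ }F(A)\simeq F(D\sqcup D)=B_{14}\ot B_{32}
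\end{equation}
which is linear for all four actions. The equivalence in it comes from Lemma \ref{lem:independent}.

Tensor \eqref{eq:saddle} with a bimodule $Y$ over the actions $3$ and $4$. The source becomes $B\ot(B\ot_{B^e}Y)$ and the target becomes $B\ot_BY\ot_BB\simeq Y$. By adjunction we get a map, natural in $Y$,
\[
\nu_Y:B\ot_{B^e}Y\longrightarrow\Hom_{B^e}(B,Y).
\]

For $Y=B$ the tensor product attaches a band to $A$ joining its two boundary circles. The result is $\Sigma$, and the band closes the second strip to a non-separating annulus. By Lemma \ref{lem:independent}, the gluing map $F(A)\ot_{B^e}B\to F(\Sigma)$ agrees with the one for attaching the band to $D\sqcup D$. The latter is the equivalence $B\ot_BB\ot_BB\simeq B$ used in the definition of $\nu_B$. Naturality of $c$ now shows that $\nu_B(u)$ sends $1$ to $h(u)$. As $\nu_B(u)$ is $B$-linear and $h(u)$ is a unit, $\nu_B(u)$ is an equivalence.

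Write $B$ as a filtered colimit of perfect bimodules $Y_i$. The class $u\in H(B\ot_{B^e}B)$ lifts to $H(B\ot_{B^e}Y_i)$ for some $i$. By naturality of $\nu$, the equivalence $\nu_B(u)$ factors through $Y_i$. Hence $B$ is a retract of a perfect bimodule.
\end{proof}

\subsection{Modular invariance and the Mukai pairing}
The underlying complex of $B$ is perfect. The bimodule structure $B\ot B^{\op}\to\End(V)$ therefore induces the \emph{Mukai pairing}
\begin{equation}\label{eq:mukai}
\HH(B)\ot\HH(B^{\op})\longrightarrow\HH(\End(V))\simeq K .
\end{equation}
If $B$ is also smooth, this pairing is perfect \cite{Shklyarov}. The reason is the same over $K$ as over $k$. The category of perfect $B$-modules is dualizable among small idempotent complete $K$-linear stable categories, $\HH$ is a symmetric monoidal functor on these, and \eqref{eq:mukai} is the image of the evaluation.

\begin{prop}\label{prop:modular}
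Let $V\ne0$. There are equivalences $\HH(B)\simeq U\simeq\HH(B^{\op})$ under which the Mukai pairing becomes, on homology, a non-zero multiple of the supertrace form
$(u,u')\mapsto\str\big(\rho(u)\rho(u')\big)$.
\end{prop}
\begin{proof}
Choose disjoint arcs $I_+,I_-\subset S^1$. The annuli $A_\pm=I_\pm\times S^1$ lie in the torus $T=S^1\times S^1$. We compute the composite
\begin{equation}\label{eq:torus}
\int_{A_+}V\ot\int_{A_-}V\longrightarrow\int_TV\xrightarrow{\ c_T\ }F(T)=K
\end{equation}
by cutting $T$ in two directions.

First cut along $S^1\times\{\mathrm{pt}\}$. The strips $I_\pm\times I$ form a subalgebra of $A=S^1\times I$, over which the module $D$ gives the diagonal bimodule. So the composite of algebra maps
\[
B\ot B^{\op}\longrightarrow U\xrightarrow{\ c_A\ }F(A)\simeq\End(V)
\]
is the bimodule structure. The cyclic bar constructions of the strips and of $A$ are augmented by $A_+\sqcup A_-$ and by $T$. By naturality of $c$, the map \eqref{eq:torus} is therefore the Mukai pairing followed by the augmentation $K\simeq\HH(F(A))\to F(T)=K$. The restriction of this augmentation to $F(A)=V\ot V$ is the non-degenerate pairing of $V$. Hence the augmentation is a non-zero scalar.

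Now cut along the boundaries of $A_+$ and $A_-$. Identify both with $A$, so that the $I$-direction is that of the first factor of $T$. By naturality, \eqref{eq:torus} is $c_A\ot c_A$ followed by the value of $Z$ on the complement of $A_+\sqcup A_-$. This complement consists of two cylinders, each joining the outgoing circle of one annulus to the incoming circle of the other. By Lemma \ref{lem:annulus} the composite is the supertrace form.
\end{proof}

\begin{cor}\label{cor:34}
If $Z$ is indecomposable and $B$ is homologically smooth, then $V$ is Azumaya.
\end{cor}
\begin{proof}
The supertrace form on $H(U)$ is non-degenerate, so $\rho$ is injective on homology. A nilpotent ideal of $H(U)$ lies in the kernel of the form, since nilpotent operators have supertrace zero. Thus $H(U)$ is a finite-dimensional semisimple superalgebra, and the superalgebra $\Lambda$ of $H(U)$-linear endomorphisms of $H(V)$ is semisimple as well.

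The image of $H(U)$ contains all multiplication operators. Hence $\Lambda$ is a subalgebra of the local algebra $\End_{H(V)}(H(V))=H(V)$. Its intersection with the maximal ideal is a nilpotent ideal, so it vanishes and $\Lambda=k$. By the double centralizer theorem $H(U)\to\End_k(H(V))$ is surjective. Finally $V$ is a non-zero perfect $K$-module, so it is dualizable and $V\ot-$ is conservative.
\end{proof}

\begin{proof}[Proof of Theorem A]
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3)$\Rightarrow$(4) are Lemma \ref{lem:12}, Proposition \ref{prop:23} and Corollary \ref{cor:34}. If $V$ is Azumaya, then $H(V)\neq0$ and $H(U)=\End_k(H(V))$, which gives (1).
\end{proof}

\subsection{History}\label{hist2}
For ordinary Frobenius algebras, semisimplicity is equivalent to invertibility of the Euler class \cite{Abrams}. This is the starting point of \cite{Teleman}, where the inverse of the Euler class moves every computation into the stable range of the mapping class group. That method is not available for a simple theory of rank greater than one, whose Euler class is nilpotent. The passage from a non-degenerate trace form to semisimplicity is classical. Proposition \ref{prop:modular} has a counterpart in the theory of modular functors, where the same change of direction on the torus forces the $S$-matrix to be invertible \cite{BakalovKirillov}.

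\section{Computing the extensions}

We return to a general $\C$. We write $\Ps(-)$ for presheaves of spaces and $\PrL$ for the symmetric monoidal category of presentable categories and colimit preserving functors.

\subsection{Theories and slice categories}
The source functor $\Fun(\Delta^1,\Bord)\to\Bord$ is a symmetric monoidal cartesian fibration whose cartesian arrows are closed under disjoint union. By monoidal straightening \cite{Ramzi} it corresponds to a lax symmetric monoidal functor $N\mapsto\Bord_{N/}$ on $\Bord^{\op}$. A monoidal natural transformation from this functor to the constant functor $\C$ will be called a \emph{monoidal cocone}.

\begin{lem}\label{lem:cocone}
The space of theories is equivalent to the space of monoidal cocones. The cocone of $Z$ has the components $X_N=Z\circ t:\Bord_{N/}\to\C$.
\end{lem}
\begin{proof}
A monoidal cocone is a symmetric monoidal functor $\Fun(\Delta^1,\Bord)\to\C$ which inverts the cartesian arrows. These are precisely the arrows inverted by the target functor $\Fun(\Delta^1,\Bord)\to\Bord$. The target functor is symmetric monoidal and has the fully faithful adjoint $N\mapsto\id_N$. It is therefore the symmetric monoidal localization at the cartesian arrows.
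\end{proof}

\subsection{Localization at discs}
For a surface $S$ let $E_S=\Emb(-,S)\in\Ps(\Disk)$. This is the factorization homology of the universal framed $E_2$-algebra, so \eqref{eq:excision} applies to it. For $C\in\Bord_{N/}$, the presheaf $E_C$ is a left $E_{N\times I}$-module. Extending by colimits gives a $\Ps(\Disk)$-linear functor
\[
\Phi_N:\Ps(\Bord_{N/})\longrightarrow\LMod_{E_{N\times I}}(\Ps(\Disk)).
\]
We call the maps inverted by $\Phi_N$ \emph{disc equivalences}.

\begin{lem}\label{lem:localization}\mbox{}
\begin{enumerate}
\item The functor $\Phi_N$ is a localization in $\PrL$.
\item Disc equivalences are preserved by the colimit preserving extensions of the functors $C^*$, and by the external product with any presheaf.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\Disk_N\subset\Bord_{N/}$ be the full subcategory on the objects $\id_N\sqcup D'$ with $D'\in\Disk$. Spaces of collars are contractible, so
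\begin{equation}\label{eq:collar}
\Map_{\Bord_{N/}}(\id_N\sqcup D',C)\simeq\Emb(D',C)=E_C(D').
\end{equation}
It follows that the underlying presheaf of $\Phi_N(G)$ is $D'\mapsto G(\id_N\sqcup D')$. The disc equivalences are thus the maps inverted by the restriction $\Ps(\Bord_{N/})\to\Ps(\Disk_N)$, which is a localization. So $\Phi_N$ factors through a colimit preserving functor on $\Ps(\Disk_N)$. This functor takes $\id_N\sqcup D'$ to the free module on $D'$, and by \eqref{eq:collar} it is fully faithful on $\Disk_N$. These free modules generate under colimits, and the functors they corepresent preserve all colimits. Hence the functor is an equivalence \cite[5.1.6.11]{HTT}.

(2) For $C:M\to N$ there are natural equivalences
\begin{equation}\label{eq:Phi}
\Phi_M(C^*G)\simeq E_C\ot_{E_{N\times I}}\Phi_N(G),\qquad
\Phi_{M\sqcup N}(G'\boxtimes G)\simeq\Phi_M(G')\ot\Phi_N(G).
\end{equation}
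Indeed all terms preserve colimits in each variable. On representables the two formulas are excision and monoidality of factorization homology.
\end{proof}

Localization is symmetric monoidal as a functor of a presentable category together with a class of arrows. By Lemma \ref{lem:localization}, the categories $\LMod_{E_{N\times I}}(\Ps(\Disk))$ therefore form a lax symmetric monoidal functor $\Bord^{\op}\to\PrL$. The $\Phi_N$ form the universal monoidal transformation which inverts the disc equivalences.

A lax symmetric monoidal functor to modules over a commutative algebra $\mathcal A$ in $\PrL$ is the same as a lax symmetric monoidal functor to $\PrL$ together with an algebra map from $\mathcal A$ to its value on $\emptyset$. This follows by viewing both as commutative algebras for Day convolution \cite[\S2.2.6]{HA}. Our functor has the value $\Ps(\Disk)$ on $\emptyset$, so it lifts to $\Ps(\Disk)$-modules.

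\begin{df}
A framed $E_2$-algebra $V$ extends to an algebra map $\Ps(\Disk)\to\C$ in $\PrL$. Base change along it defines a lax symmetric monoidal functor
\[
\Qc_V:\Bord^{\op}\longrightarrow\Mod_\C(\PrL).
\]
\end{df}

By \cite[4.8.4.6]{HA} and \eqref{eq:Phi} we have
\[
\Qc_V(N)\simeq\LMod_{U(N)}(\C),\qquad \Qc_V(C)\simeq\Big(\int_CV\Big)\ot_{U(N)}- ,
\]
and the lax structure is the tensor product of modules. By \cite[4.8.5.16]{HA}, $\Qc_V$ is in fact strong symmetric monoidal.

\begin{prop}\label{prop:trivializations}
For every framed $E_2$-algebra $V$, the space of monoidal natural transformations from $\Qc_V$ to the constant functor $\C$ is the union of those components of $\Th(V)$ on which all correlators are equivalences.
\end{prop}
\begin{proof}
Apply the universal properties of base change, of localization and of presheaves. They show that such a transformation consists of a monoidal cocone $(X_N)$ and an identification $X_\emptyset|_{\Disk}\simeq V$, subject to one condition: each colimit preserving extension $\bar X_N:\Ps(\Bord_{N/})\to\C$ inverts the disc equivalences. By Lemma \ref{lem:cocone} the data form a point $Z$ of $\Th(V)$, with $X_\emptyset=F$.

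Every $N$ bounds a surface $S$, and $\bar X_N=\bar X_\emptyset\circ S^*$. By Lemma \ref{lem:localization}(2), the condition for $\emptyset$ implies the condition for all $N$. Let $i:\Disk\to\Surf$ be the inclusion. The functor $\bar X_\emptyset$ inverts the disc equivalences if and only if it inverts the counits $i_!i^*G\to G$, and it suffices to test representable $G$. For the presheaf represented by $S$, the image of the counit is $c_S$.
\end{proof}

\subsection{The anomaly}
The $\C$-modules in $\PrL$ which are equivalent to $\C$, together with their equivalences, form the infinite loop space $\Omega^\infty\Sigma\,\pic(\C)$.

\begin{prop}\label{prop:anomaly}
If $V$ is Azumaya, then $\Qc_V$ takes values in $\Omega^\infty\Sigma\,\pic(\C)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:morita} the disc $S^1\to\emptyset$ induces an equivalence $\C\to\Qc_V(S^1)$. In particular every $\Qc_V(N)$ is equivalent to $\C$. The disc $\emptyset\to S^1$ is the transpose of the first disc under the self-duality of $S^1$. Since $\Qc_V$ preserves transposes, it too induces an equivalence. Each of the two pairs of pants gives the identity of $S^1$ when one leg is closed with a disc, so both induce equivalences. Up to homotopy, these four cobordisms and the invertible ones generate all cobordisms under composition and disjoint union.
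\end{proof}

The classifying space of $\Bord$ is $\Omega^\infty\Sigma MTSO(2)$ as an infinite loop space \cite{GMTW,Nguyen}. It is connected, so it equals $\Omega^\infty\Sigma\mt$. Thus the space of invertible theories is $\Map(\Sigma\mt,\pic(\C))$. For Azumaya $V$, the functor $\Qc_V$ factors through the classifying space and is the same as a map of spectra $\Sigma\mt\to\Sigma\,\pic(\C)$.

\begin{df}
The \emph{anomaly} $\alpha_V:\mt\to\pic(\C)$ is the desuspension of this map.
\end{df}

\begin{proof}[Proof of Theorem B]
By Propositions \ref{prop:allcorrelators} and \ref{prop:trivializations}, all of $\Th(V)$ is the space of monoidal transformations from $\Qc_V$ to the constant functor. Both functors are strong symmetric monoidal and $\Bord$ has duals, so every such transformation is invertible. Hence $\Th(V)$ is the space of paths from $\alpha_V$ to $0$ in $\Map(\mt,\pic(\C))$.

If such a path exists, composition with it is an equivalence from the loop space $\Map(\Sigma\mt,\pic(\C))$ to this space of paths. The loop belonging to an invertible theory $L$ is the automorphism of the constant functor with components $L(N)\ot-$. It replaces the cocone $(C:N\to P)\mapsto Z(P)$ by $C\mapsto L(N)\ot Z(P)$. The equivalences $L(C):L(N)\to L(P)$ identify the latter with the cocone of $L\ot Z$.
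\end{proof}

\subsection{Vanishing of the anomaly}\label{par:vanishing}
For use in \S4 we allow parameters. Let $R=k[[t_1,\dots,t_r]]$ with $r\geq0$, and let $\C_R$ be the category of $(t_1,\dots,t_r)$-complete modules over $R[\beta^{\pm1}]$. Reduction modulo the $t_i$ is a conservative, colimit preserving, symmetric monoidal functor $\C_R\to\Mod_K$. If the reduction of a module has finite-dimensional homology in even degrees, then the module is free of finite rank. Indeed the layers of its adic tower are even, so a basis lifts.

\begin{prop}\label{prop:vanishing}
Every map $\mt\to\pic(\C_R)$ is nullhomotopic. The group of equivalence classes of invertible theories in $\C_R$ is $R^\times\times\prod_{j\ge1}R$.
\end{prop}
\begin{proof}
By Madsen and Weiss \cite{MW} we have $\Omega^\infty\mt\simeq\Z\times B\Gamma_\infty^+$, where $\Gamma_\infty$ is the stable mapping class group. Thus $\pi_0\mt=\Z$, detected by $\chi/2$, and $\pi_1\mt=0$. The rational cohomology of the spectrum $\mt$ vanishes in odd degrees and is spanned by $\kappa_j$ in degree $2j$.

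An invertible object of $\C_R$ is a shift of the unit, so $\pi_0\pic(\C_R)=\Z/2$. Multiplication by the Hopf map $\eta$ sends the odd line to its symmetry $-1\in R^\times=\pi_1\pic(\C_R)$. Since $\pi_1\mt=0$, any map $\mt\to\pic(\C_R)$ is zero on $\pi_0$. It therefore lifts to the connected cover $\Sigma\,\mathrm{gl}_1$, where $\mathrm{gl}_1$ is the spectrum of units of $R[\beta^{\pm1}]$.

The inclusion of $R$ splits off $\pi_0\mathrm{gl}_1=R^\times$, and the higher homotopy groups are rational. Hence $\mathrm{gl}_1\simeq HR^\times\times\prod_{j\ge1}\Sigma^{2j}HR$. As $H_0(\mt;\Z)=\Z$ and $H_1(\mt;\Z)=0$, we find
\[
[\mt,\Sigma\,\mathrm{gl}_1]=H^1(\mt;R^\times)\times\prod_{j\ge1}H^{2j+1}(\mt;R)=0 .
\]
Likewise $[\Sigma\mt,\pic(\C_R)]=[\mt,\mathrm{gl}_1]=H^0(\mt;R^\times)\times\prod_{j\geq1} H^{2j}(\mt;R)$.
\end{proof}

If the higher part of $\mathrm{gl}_1$ is split by the logarithm, then the theory with parameters $(s_0,s_1,\dots)$ assigns to a family of closed surfaces the class displayed in Theorem C.

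\begin{proof}[Proof of Theorem C]
The first two assertions follow from Theorem B and Proposition \ref{prop:vanishing} with $r=0$. By Theorem A the theories with Azumaya state algebra are the simple ones, which gives the bijection.
\end{proof}

\subsection{History}\label{hist3}
Brochier and Woike \cite{BW} classify modular functors with values in a $(2,1)$-category by their genus zero part, using factorization homology. They prove that the extension is unique up to projective equivalence, and that cofactorizability suffices for existence. Theorem B is an $\infty$-categorical counterpart of these results. Their correlators on handlebodies play the role of our maps $c_S$. Our proof uses no presentation of the mapping class groups and starts without a cyclic structure, and it keeps track of the invertible theories.

The idea that an invertible $E_2$-algebra defines an invertible three-dimensional theory with an anomalous theory on its boundary is well known, see \cite{LurieTFT,FT,BJSS}. Criteria for invertibility are proved in \cite{BJSS,Bustillo,SSS}. A functor from bordisms to a Morita category of presheaves on discs, closely related to $\Qc_V$, is constructed in \cite{KK}. We do not use the cobordism hypothesis. For the filtration of arbitrary theories by genus we refer to \cite{Steinebrunner}.

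\section{Landau--Ginzburg models}

\subsection{Polyvector fields}
Let $R$ be as in \S\ref{par:vanishing}. Let $W\in R[[x_1,\dots,x_n]]$ be such that its reduction modulo the $t_i$ has an isolated critical point at the origin, and let $\omega$ be a relative volume form. Put
\[
\PV(W,\omega)=R[[x]][\xi_1,\dots,\xi_n][\beta^{\pm1}],\qquad d=\beta^{-1}\{W,-\},
\]
where the $\xi_i=\del/\del x_i$ have homological degree $-1$ and the bracket is the Schouten bracket. The divergence of $\omega$ makes this a dg Batalin--Vilkovisky algebra. As a complex it is the Koszul complex of the regular sequence $\del_1W,\dots,\del_nW$. Its homology is the Jacobian ring $J=R[[x]]/(\del_iW)$, which is free of finite rank over $R$.

Fix a Drinfeld associator over $k$. It gives an equivalence between the chains on the framed little discs operad and the Batalin--Vilkovisky operad, which restricts to an equivalence between the chains on the little discs operad and the Gerstenhaber operad \cite{Tamarkin,Severa}. Through it we regard $\PV(W,\omega)$ as a framed $E_2$-algebra in $\C_R$.

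\begin{prop}\label{prop:LG}
The algebra $V=\PV(W,\omega)$ is Azumaya in $\C_R$.
\end{prop}
\begin{proof}
The module $V$ is free of finite non-zero rank. Whether $\rho$ is an equivalence can be tested after reduction, so assume $R=k$.

\emph{Step 1: an algebraic model.} The algebra $U$ is the derived enveloping algebra of the underlying $E_2$-algebra, and $\rho$ is its canonical action \cite{Francis}. We may therefore compute with the Gerstenhaber algebra and forget $\omega$. By finite determinacy we may assume that $W$ is a polynomial. Choose a polynomial $f$ with $f(0)\neq0$ such that the origin is the only critical point of $W$ in the spectrum of $\mathcal O=k[x][f^{-1}]$. The subalgebra $V_0=\mathcal O[\xi][\beta^{\pm1}]$ is then quasi-isomorphic to $V$.

\emph{Step 2: the enveloping algebra.} The enveloping algebra of a dg Gerstenhaber algebra $G$ is that of the Lie--Rinehart algebra $\Omega^1_G[1]$. If $\Omega^1_G$ is projective as a graded module, it has an exhaustive increasing filtration with associated graded $\mathrm{Sym}_G(\Omega^1_G[1])$, by \cite{Rinehart}. Take a cellular resolution $V'\to V_0$ of Gerstenhaber algebras. Then $V'$ is also cofibrant as a commutative algebra, while $V_0$ is obtained from a smooth algebra by attaching finitely many cells. In both cases $\Omega^1$ is the cotangent complex. Hence the map of enveloping algebras is a quasi-isomorphism, and $U$ is the underived enveloping algebra of $V_0$.

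Since $\{\xi_i,x_j\}=\delta_{ij}$, the bracket identifies $\Omega^1_{V_0}[1]$ with the derivations of $V_0$. Thus $U$ is the algebra of differential operators on $V_0$, with its usual action.

\emph{Step 3: the action.} Let $P\to J$ be the Koszul resolution over $\mathcal O$, and write $\mathcal D(-,-)$ for differential operators between $\mathcal O$-modules. Up to regrading and adjoining $\beta^{\pm1}$, the map $\rho$ is the inclusion $\mathcal D(P,P)\to\Hom_k(P,P)$. The complex $P$ is bounded with finite free terms, so $\mathcal D(P,-)$ and $\Hom_k(P,-)$ preserve quasi-isomorphisms. It is enough to treat the inclusion
\begin{equation}\label{eq:diffops}
\mathcal D(P,J)=\Hom_{\mathcal O}\big(P,\mathcal D(\mathcal O,J)\big)\longrightarrow\Hom_{\mathcal O}\big(P,\Hom_k(\mathcal O,J)\big)=\Hom_k(P,J),
\end{equation}
where $\mathcal O$ acts on the inner terms by precomposition. Let $\mathfrak n$ be the ideal of the origin. As $J$ is killed by a power of $\mathfrak n$, a linear map $\mathcal O\to J$ is a differential operator exactly when it kills a power of $\mathfrak n$. So $\mathcal D(\mathcal O,J)$ is the $\mathfrak n$-power torsion submodule of the injective module $\Hom_k(\mathcal O,J)$. Since $\mathcal O$ is noetherian, it is injective as well. We may therefore replace $P$ by $J$ on both sides of \eqref{eq:diffops}. Both sides then become $\Hom_k(J,J)$, and the map becomes the identity.
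\end{proof}

\begin{ex}
For $W=x^3$ the homology is $k[x]/(x^2)$. The product, the bracket and the Batalin--Vilkovisky operator on homology all preserve the ideal $(x)$. Nevertheless $H(U)$ is the algebra of all $2\times2$ matrices, and some class in it sends $x$ to $1$. Simplicity is thus a property of the chain level structure.
\end{ex}

\subsection{The operations in higher genus}
Let $Z$ be a theory in $\C_R$ with state algebra $\PV(W,\omega)$. A cobordism $C$ with $p$ incoming and $q$ outgoing circles gives classes
\[
Z_j(C)\in H^{2j}(B\Diff_\del(C);k)\ot_k\Hom_R(J^{\ot p},J^{\ot q}),\qquad j\geq 0.
\]

\begin{proof}[Proof of Theorem D]
Parts (1) and (2) follow from Propositions \ref{prop:LG} and \ref{prop:vanishing} and Theorems A and B. In (2) the theories take values in $\C_R$.

For (3), note that the gradient of $W$ makes $k[[x]]$ a finite flat algebra over $k[[y_1,\dots,y_n]]$. It is generically \'etale because the characteristic is zero. Choose $a\in k^n$ so that the line $y=ta$ does not lie in the discriminant. Put $R=k[[t]]$ and $W_t=W-t\sum a_ix_i$. The Jacobian ring $J_t$ of $W_t$ becomes \'etale after inverting $t$. By (2) there is a theory $Z$ in $\C_R$ with state algebra $\PV(W_t,\omega)$. Its Euler class $e\in J_t$ is invertible in $J_t[t^{-1}]$.

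We now use Teleman's stabilization argument \cite{Teleman}. Let $C$ be connected with non-empty boundary, and let $C_g$ be obtained by attaching a surface of genus $g$ with two boundary circles to one boundary circle of $C$. The restriction of $Z_j(C_g)$ to $B\Diff_\del(C)$ is $Z_j(C)$ multiplied by $e^g$ in the corresponding variable. For large $g$ the group $H^{2j}(B\Diff_\del(C_g);k)$ is spanned by monomials in the $\kappa$-classes \cite{Harer,MW}, and these restrict to the same monomials on $B\Diff_\del(C)$.

Let $\bar H$ be the quotient of $H^{2j}(B\Diff_\del(C);k)$ by the span of these monomials. It follows that the image of $Z_j(C)$ in the free $R$-module $\bar H\ot_k\Hom_R(J_t^{\ot p},J_t^{\ot q})$ is $t$-power torsion, and hence zero. Setting $t=0$ proves (3) for one theory with state algebra $\PV(W,\omega)$. By Theorem C every other such theory is the tensor product of this one with an invertible theory. The classes of an invertible theory are polynomials in the $\kappa$-classes by the same stabilization argument.
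\end{proof}

\subsection{History}
Teleman asks in the introduction of \cite{Teleman} whether the higher genus Landau--Ginzburg model extends to the discriminant, where the semisimple data blow up. For ancestor potentials this was proved by Milanov \cite{Milanov}. Chain level theories can be built from the open sector, by applying \cite{Costello} or the cobordism hypothesis \cite{LurieTFT} to matrix factorizations, which form a smooth and proper Calabi--Yau category \cite{Dyckerhoff}. Theorem D constructs the theory from the closed genus zero sector alone. Its main new content is the uniqueness at the singular point itself: a theory with this state algebra need not be assumed to come from a category of branes, or to deform to a semisimple theory.

\begin{thebibliography}{GMTW}

\bibitem[Ab]{Abrams} L.~Abrams, \emph{The quantum Euler class and the quantum cohomology of the Grassmannians}, Israel J. Math. 117 (2000).

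\bibitem[AF]{AF} D.~Ayala and J.~Francis, \emph{Factorization homology of topological manifolds}, J. Topol. 8 (2015).

\bibitem[BaK]{BakalovKirillov} B.~Bakalov and A.~Kirillov, \emph{Lectures on tensor categories and modular functors}, Amer. Math. Soc., 2001.

\bibitem[BK]{BK} C.~Berger and R.~M.~Kaufmann, \emph{Trees, graphs and aggregates: a categorical perspective on combinatorial surface topology, geometry, and algebra}, arXiv:2201.10537.

\bibitem[BJSS]{BJSS} A.~Brochier, D.~Jordan, P.~Safronov and N.~Snyder, \emph{Invertible braided tensor categories}, Algebr. Geom. Topol. 21 (2021).

\bibitem[BW]{BW} A.~Brochier and L.~Woike, \emph{A classification of modular functors via factorization homology}, arXiv:2212.11259.

\bibitem[Bu]{Bustillo} P.~Bustillo Vazquez, \emph{Fully-dualizable and invertible $\mathcal E_n$-algebras}, arXiv:2603.05688.

\bibitem[Co]{Costello} K.~Costello, \emph{Topological conformal field theories and Calabi--Yau categories}, Adv. Math. 210 (2007).

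\bibitem[Dy]{Dyckerhoff} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).

\bibitem[Fr]{Francis} J.~Francis, \emph{The tangent complex and Hochschild cohomology of $\mathcal E_n$-rings}, Compos. Math. 149 (2013).

\bibitem[FT]{FT} D.~Freed and C.~Teleman, \emph{Relative quantum field theory}, Comm. Math. Phys. 326 (2014).

\bibitem[GMTW]{GMTW} S.~Galatius, I.~Madsen, U.~Tillmann and M.~Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. 202 (2009).

\bibitem[Gi]{Giansiracusa} J.~Giansiracusa, \emph{The framed little 2-discs operad and diffeomorphisms of handlebodies}, J. Topol. 4 (2011).

\bibitem[Ha]{Harer} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

\bibitem[KK]{KK} M.~Krannich and A.~Kupers, \emph{The Disc-structure space}, Forum Math. Pi 12 (2024).

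\bibitem[Lu1]{HTT} J.~Lurie, \emph{Higher topos theory}, Princeton Univ. Press, 2009.

\bibitem[Lu2]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Lu3]{LurieTFT} J.~Lurie, \emph{On the classification of topological field theories}, Current Developments in Mathematics 2008.

\bibitem[MW]{MW} I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[Mi]{Milanov} T.~Milanov, \emph{Analyticity of the total ancestor potential in singularity theory}, Adv. Math. 255 (2014).

\bibitem[Ng]{Nguyen} H.~K.~Nguyen, \emph{On the infinite loop space structure of the cobordism category}, Algebr. Geom. Topol. 17 (2017).

\bibitem[Ra]{Ramzi} M.~Ramzi, \emph{A monoidal Grothendieck construction for $\infty$-categories}, arXiv:2209.12569.

\bibitem[Ri]{Rinehart} G.~Rinehart, \emph{Differential forms on general commutative algebras}, Trans. Amer. Math. Soc. 108 (1963).

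\bibitem[SSS]{SSS} C.~Scheimbauer, P.~Steffens and W.~Stewart, \emph{On dualizability and invertibility in the higher Morita category}, arXiv:2607.16953.

\bibitem[Se]{Severa} P.~\v{S}evera, \emph{Formality of the chain operad of framed little disks}, Lett. Math. Phys. 93 (2010).

\bibitem[Sh]{Shklyarov} D.~Shklyarov, \emph{Hirzebruch--Riemann--Roch-type formula for DG algebras}, Proc. London Math. Soc. 106 (2013).

\bibitem[St]{Steinebrunner} J.~Steinebrunner, \emph{2-dimensional TFTs via modular $\infty$-operads}, arXiv:2506.22104.

\bibitem[Ta]{Tamarkin} D.~Tamarkin, \emph{Formality of chain operad of little discs}, Lett. Math. Phys. 66 (2003).

\bibitem[Te]{Teleman} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\end{thebibliography}

\end{document}
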